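# Bayesian GMM and quantile regression up to dimension √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $p$ parameters identified by $m\ge p$ moment conditions that may be discontinuous in the parameter. Up to logarithms, we prove that the Bayesian GMM quasi-posterior selects the true model and gives oracle-efficient credible intervals when $m^2\ll n$. Its $d$-dimensional marginals are Gaussian in total variation when $m^2d\ll n$. Both conditions are sharp over the class of models considered. For quantile moments with $m\asymp p$, the previous condition was $p^5\ll n$. We also prove that the ordinary quantile regression estimator is asymptotically normal when $p^2\ll n$, improving the condition $p^3\ll n$ that goes back to Welsh (1989).

## 1. Introduction

The quasi-posterior of Kim (2002) and Chernozhukov and Hong (2003) replaces the negative log-likelihood by a GMM criterion. A principal use is inference from discontinuous moments, as in quantile regression with or without instruments. We determine how large the dimension can be before this inference fails. Throughout the introduction, $\ll$ ignores powers of $\log n$.

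**Previous Bayesian results.** Belloni and Chernozhukov (2009) proved a Bernstein–von Mises (BvM) theorem with $m\asymp p$ growing. Li and Jiang (2016) added model selection consistency and an oracle property. These results need $p^4\ll n$ for smooth moments and $p^5\ll n$ for quantile moments. For smooth likelihoods, Katsevich (2023) reached $p^2\ll n$, and Li and Lu (2026) proved an oracle BvM theorem for sparse generalized linear models. The last two results do not cover discontinuous criteria.

**Previous frequentist results.** For smooth estimating equations, $p^2\ll n$ suffices for asymptotic normality and is in general necessary (Portnoy 1988; Lin et al. 2024). For quantile regression with a general design, the best condition I know is $p^3\ll n$ (Welsh 1989; He and Shao 2000; Pan and Zhou 2021; see also Belloni et al. 2019). It comes from a Bahadur remainder of order $(p^3/n)^{1/4}$. He, Pan, Tan and Zhou (2023) reached $p^{8/3}\ll n$ for a smoothed estimator and attributed the gain to smoothing.

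**New results.** For quantile moments with $m\asymp p$, the comparison is as follows.

| Conclusion | Previously | Here |
|---|---|---|
| Posterior selection consistency | $p^5\ll n$ | $p^2\ll n$ |
| Valid, efficient credible intervals | $p^5\ll n$ | $p^2\ll n$ |
| Joint BvM in total variation | $p^5\ll n$ | $p^3\ll n$ |
| Required size of nonzero coefficients | $\gg\sqrt{p/n}$ | $\gg1/\sqrt n$ |
| Normality of the quantile regression estimator | $p^3\ll n$ | $p^2\ll n$ |

Thus discontinuous moments allow the same dimension as smooth ones for inference on a scalar. In the range $n^{1/3}\ll p\ll n^{1/2}$, the quasi-posterior can be asymptotically singular to its Gaussian approximation while its credible intervals remain correct.

**Method.** Earlier proofs bound an empirical process uniformly over a ball, which costs a factor $\sqrt p$. We evaluate it only at draws from quasi-posteriors. Deleting one observation changes the density of such a draw by a factor of about $1\pm\sqrt{m/n}$. Since increments of quantile moments are small in $L^1$, this stability controls the process. To reach a point estimator, we chain draws at decreasing temperatures.

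Several ingredients come from learning theory. Stability of Gibbs draws underlies the exponential mechanism of differential privacy (McSherry and Talwar 2007; Dimitrakakis et al. 2013). Lemma 5 is a version of the principle that privacy implies generalization (Dwork et al. 2015; for multiplicative bounds, Feldman and Steinke 2017). Chaining of information bounds appears in Asadi, Abbe and Verdú (2018). We prove the versions we need.

**Scope.** We assume i.i.d. data, exponential tails and dimension-free regularity constants. For quantile regression this is the usual random-design setting, with subexponential covariates allowed. Fixed designs are not covered. Our assumptions are not nested with those of Li and Jiang, who allow heavier tails, some growing constants and more general estimated weights. Our Bayesian theorem, unlike theirs, needs no entropy condition. Logarithmic factors are not optimized.

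## 2. Results

Let $D_1,\dots,D_n$ be i.i.d. with law $P$. Let $g_\theta=g(\cdot,\theta)\in\mathbb R^m$ be jointly measurable, with $\theta\in\Theta\subset\mathbb R^p$. Everything may depend on $n$ except a constant $K\ge1$. Unless stated otherwise, $p\le m\le\sqrt n$. Write
$$\bar g(\theta)=P_ng_\theta,\quad \gamma(\theta)=Pg_\theta,\quad \mathbb G_n=\sqrt n(P_n-P),\quad \ell=\log n,\quad \kappa=m/\sqrt n .$$
The true value satisfies $\gamma(\theta^*)=0$, and $Z=\sqrt n\,\bar g(\theta^*)$. The set $\Theta$ contains the ball $B^*$ of radius $1/K$ about $\theta^*$.

Constants $c,C$ depend only on the constants in the hypotheses, and $n$ is always sufficiently large. A sequence is *negligible* if it is $O(n^{-A})$ for every $A$, uniformly under the hypotheses. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $x\prec y$ if $x\le\ell^Cy$ w.o.p. for some $C$. A random vector $U$ is *subexponential* if $\mathbb E\exp(|u^\top U|/K)\le2$ for every unit vector $u$.

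**(A1)** $g(D,\theta)$ is subexponential for each $\theta\in\Theta$.

**(A2)** $P|u^\top(g_\theta-g_{\theta'})|\le K|\theta-\theta'|$ for unit $u$ and $\theta,\theta'\in B^*$.

**(A3)** For some $m\times p$ matrix $G$ and all $\theta,\theta'\in B^*$,
$$|\gamma(\theta)-\gamma(\theta')-G(\theta-\theta')|\le K|\theta-\theta'|\,(|\theta-\theta^*|+|\theta'-\theta^*|).$$
The singular values of $G$ and of $V=\operatorname{Var}g(D,\theta^*)$ lie in $[1/K,K]$.

**(A4)** $|\gamma(\theta)|\ge K^{-1}\min(1,|\theta-\theta^*|)$ on $\Theta$.

### Bayesian GMM

The quasi-posterior is
$$\Pi(d\theta)\propto e^{-H(\theta)}\Pi_0(d\theta),\qquad H(\theta)=\tfrac n2\,\bar g(\theta)^\top V_n^{-1}\bar g(\theta).$$

**(W)** $V_n=V_0+P_nvv^\top$, where $V_0\succeq0$ is deterministic and $v(D)$ is subexponential. The mean $\bar V=\mathbb EV_n$ satisfies $\|\bar V-V\|\le K/\ell$.

The prior $\Pi_0$ is constructed as follows. Draw a support $S$ from a law $\pi$. Draw the coordinates in $S$ independently from a density $\varphi\le K$, and set the others to zero. Then condition on $\theta\in\Theta$.

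**(P)** There is a set $S^*\supset\operatorname{supp}\theta^*$ with the following properties.

- The sets with $|S\setminus S^*|=a$ and $|S^*\setminus S|=b$ have total $\pi$-mass at most $\pi(S^*)(Kp)^an^{Kb}$.
- If $j\in S^*$ is omitted by some $S$ with $\pi(S)>0$, then $|\theta_j^*|\ge\ell^2/\sqrt n$.
- Within distance $1/K$ of each $\theta^*_j$, $j\in S^*$, the density $\varphi$ is $K$-Lipschitz and at least $1/K$.

For variable selection, take $S^*=\operatorname{supp}\theta^*$. The first property then holds for the uniform prior on all $2^p$ models, and for independent inclusion with probability either constant or $n^{-c}$. Without selection, take $\pi$ concentrated on $S^*=\{1,\dots,p\}$.

Let $G_*$ consist of the columns of $G$ in $S^*$. The *oracle Gaussian law* on the coordinate subspace $\mathbb R^{S^*}$ is
$$\Gamma=\mathcal N(\bar\theta,\Sigma/n),\qquad \Sigma=(G_*^\top\bar V^{-1}G_*)^{-1},\qquad\bar\theta=\theta^*-\Sigma G_*^\top\bar V^{-1}\bar g(\theta^*).$$

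**Theorem 1.** Assume (A1)–(A4), (W) and (P). There are constants $C_1,C_2$ such that the following hold when $m^2\ell^{C_1}\le n$.

(i) $\mathbb E\,\Pi(S\ne S^*)\le C_2\,p\sqrt{\ell/n}$.

(ii) Let $A$ be a deterministic $d\times p$ matrix, and let $\Pi_A,\Gamma_A$ be the laws of $A\theta$ under $\Pi,\Gamma$. Then
$$\mathbb E\,\mathrm{TV}(\Pi_A,\Gamma_A)\le\ell^{C_2}\,(m^2d/n)^{1/4}.$$

(iii) For deterministic nonzero $u\in\mathbb R^{S^*}$, equal-tailed credible intervals for $u^\top\theta^*$ have asymptotically nominal coverage. The posterior median of $u^\top\theta$ is asymptotically normal about $u^\top\theta^*$, with the oracle-efficient variance $u^\top(G_*^\top V^{-1}G_*)^{-1}u/n$.

In particular, $\mathbb E\,\mathrm{TV}(\Pi,\Gamma)\prec(m^2|S^*|/n)^{1/4}$ when $S^*$ is nonempty.

### Estimating equations

For point estimators we take $m=p$ and add the usual uniform bound.

**(U)** W.o.p., for all $\theta,\theta'\in B^*$,
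$$|\mathbb G_n(g_\theta-g_{\theta'})|\le\ell^K\big(\sqrt{p|\theta-\theta'|}+p/\sqrt n\big).$$

Applied at distance $\sqrt{p/n}$, this gives the classical remainder $(p^3/n)^{1/4}$. The next theorem improves on it.

**Theorem 2.** Assume $m=p$, (A1)–(A3) and (U). There are constants $r_0,c_0>0$ with the following property. Fix $c\ge c_0$, and call $\hat\theta$ an *approximate root* if $|\hat\theta-\theta^*|\le r_0$ and $|\bar g(\hat\theta)|\le\ell^cp/n$. Approximate roots exist w.o.p. For each deterministic unit vector $u$, uniformly over approximate roots,
$$\big|u^\top\{\sqrt n(\hat\theta-\theta^*)+G^{-1}Z\}\big|\prec\frac p{\sqrt n}+\Big(\frac pn\Big)^{1/4}.\tag{1}$$

By a union bound, the same estimate holds for the maximum over coordinates.

### Quantile moments

Let $D=(Y,X,W)$ with regressors $X\in\mathbb R^p$ and instruments $W\in\mathbb R^m$, and let
$$g(D,\theta)=W\,(1\{Y\le X^\top\theta\}-\tau).$$

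**(Q)** $X$ and $W$ are subexponential. Given $(X,W)$, $Y$ has a density $f$ that is bounded by $K$ and $K$-Lipschitz. The singular values of $V$ and of $G=\mathbb E[f(X^\top\theta^*\mid X,W)WX^\top]$ lie in $[1/K,K]$.

**Corollary 3.** Under (Q), conditions (A1)–(A3) hold with a larger $K$, and so does (U) if $m=p$. If $W=X$, then (A4) holds too. Moreover, (1) holds for:

(a) any ordinary quantile regression estimator, when $W=X$;

(b) any minimizer of $|\bar g|$ over $\Theta$, when $m=p$ and (A4) holds.

For these estimators, with $\sigma_u^2=u^\top G^{-1}VG^{-\top}u$,
$$\sup_t\Big|\mathbb P\big(\sqrt n\,u^\top(\hat\theta-\theta^*)\le\sigma_ut\big)-\Phi(t)\Big|\prec\frac p{\sqrt n}+\Big(\frac pn\Big)^{1/4}.$$

This allows heteroskedasticity and a misspecified conditional quantile. If $\mathbb P(Y\le X^\top\theta^*\mid W)=\tau$, the standard weight $V_n=\tau(1-\tau)P_nWW^\top$ satisfies (W).

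### Sharpness

**Theorem 4.** Each of the following occurs in a model satisfying (A1)–(A4), (W) and (P).

(a) With $m=p=\lfloor\sqrt n\rfloor$, condition (U) holds, but a coordinate of the exact root has asymptotic bias $n^{-1/2}$. Its credible intervals have incorrect limiting coverage.

(b) With $p=1$ and $\sqrt{6n\ell}\le m=o(n)$, we have $\Pi(S=S^*)\to0$ in probability.

(c) With $2p\le m\le\sqrt n$ and $m^2p/n\to\infty$, we have $\mathrm{TV}(\Pi,\Gamma)\to1$ in probability. The model is an instrumental median regression with Gaussian data and no selection.

Parts (a) and (b) are simple instances of known bias phenomena (Portnoy 1988; Newey and Smith 2004). The term $p/\sqrt n$ in (1) is attained in the model of (a). For $p=1$ the term $n^{-1/4}$ is attained by sample quantiles (Kiefer 1967). We do not prove a growing-dimension lower bound for the ordinary quantile regression estimator itself.

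## 3. Stability

We use three standard facts about a subexponential $U\in\mathbb R^r$ with $r\le n$. They follow from Markov's and Bernstein's inequalities, a $1/2$-net of the sphere, and Taylor expansion.

- **(F1)** For a fixed unit $u$, w.o.p. $|u^\top U|\le\ell^2$ and $|U|\le\sqrt r\,\ell^2$. Also $\mathbb P(|U|>t)\le2\cdot5^re^{-t/(2K)}$.
- **(F2)** $\mathbb P(|\mathbb G_nU|>C\sqrt x)\le e^{-x}$ for $r\le x\le n$.
- **(F3)** $\log\mathbb E\exp(w^\top\mathbb G_nU)\le\frac12w^\top\operatorname{Var}(U)w+C|w|^3/\sqrt n$ for $|w|\le c\sqrt n$.

Let a random element $\omega$ be generated from the sample with a conditional density $q(\omega\mid D_1,\dots,D_n)$ that is symmetric in the observations. Let $Q$ be the joint law of the sample and $\omega$.

**Definition.** $\omega$ is *$\varepsilon$-stable* if there is a conditional density $q^0(\omega\mid D_2,\dots,D_n)$, with corresponding joint law $Q^0$, such that $|\log(q/q^0)|\le\varepsilon$ w.o.p. under both $Q$ and $Q^0$.

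Probabilities refer to $Q$ unless stated otherwise. Stability gives a negligible $\delta$ such that, for every function $0\le h\le1$ of the sample and $\omega$,
$$\mathbb Eh\le e^\varepsilon\mathbb E^0h+\delta,\qquad\mathbb E^0h\le e^\varepsilon\mathbb Eh+\delta.\tag{2}$$
Appending an independent variable preserves stability. If two elements are conditionally independent given the sample and are $\varepsilon_1$- and $\varepsilon_2$-stable, the pair is $(\varepsilon_1+\varepsilon_2)$-stable, because the densities multiply.

**Lemma 5.** Let $\omega$ be $\varepsilon$-stable with $\varepsilon\le1$. Let $f_\omega$ be a jointly measurable family of real functions with $P\exp(|f_\omega|/C)\le2$ for every $\omega$. Then
$$|\mathbb G_nf_\omega|\prec\sqrt n\,\varepsilon\,P|f_\omega|+\sqrt{P|f_\omega|}+n^{-1/2}.$$

*Proof.* Under $Q^0$, $D_1$ is independent of $\omega$, so $|f_\omega(D_1)|\le\ell^2$ w.o.p. By (2) and symmetry, this holds under $Q$ for every observation. Hence truncating $f_\omega$ at $\ell^2$ changes $\mathbb G_nf_\omega$ by at most $n^{-1/2}$ w.o.p. Splitting into positive and negative parts and dividing by $\ell^2$, we may assume $0\le f_\omega\le1$.

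Put $\mu=Pf_\omega$, $\mathcal F_i=\sigma(\omega,D_1,\dots,D_i)$ and $\mu_i=\mathbb E[f_\omega(D_i)\mid\mathcal F_{i-1}]$. By symmetry we may use (2) with $D_i$ as the omitted observation. For $A\in\mathcal F_{i-1}$ we then have $\mathbb E^0[1_Af_\omega(D_i)]=\mathbb E^0[1_A\mu]$. Applying (2) twice gives
$$\mathbb E[1_A\mu_i]\le e^{2\varepsilon}\mathbb E[1_A\mu]+4\delta,\qquad\mathbb E[1_A\mu]\le e^{2\varepsilon}\mathbb E[1_A\mu_i]+4\delta.$$
Take $A=\{\mu_i>e^{2\varepsilon}\mu+1/n\}$ in the first inequality and $A=\{\mu>e^{2\varepsilon}\mu_i+1/n\}$ in the second. Each event has probability at most $4n\delta$. Therefore, w.o.p.,
$$|\mu_i-\mu|\le7\varepsilon\mu+1/n\quad\text{for all }i.$$

The martingale $\sum_i(f_\omega(D_i)-\mu_i)$ has increments bounded by one. Its predictable variation is at most $\sum_i\mu_i\le\sigma^2:=8n\mu+1$ w.o.p. Freedman's (1975) inequality, applied given $\omega$, bounds the probability that the variation is at most $\sigma^2$ and the martingale exceeds $t$ in absolute value by $2\exp\{-t^2/(2\sigma^2+2t/3)\}$. Take $t=\ell^2\sigma$, add $\sum_i|\mu_i-\mu|$, and divide by $\sqrt n$. ∎

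For the next lemma assume only (A1) and that $V_n$ has the form in (W) with $\bar V=I$. Write $g_1=g(D_1,\theta)$, $v_1=v(D_1)$ and
$$M=M(\theta)=\sqrt n\,\bar g(\theta),\qquad M^0=M-g_1/\sqrt n,\qquad V^0=V_n-v_1v_1^\top/n.$$
Truncation at $|v|\le\sqrt m\ell^2$ and the matrix Bernstein inequality (Tropp 2012) give
$$\|V_n-I\|+\|V^0-I\|\prec\sqrt{m/n}.\tag{3}$$
Replace either matrix by $I$ if its spectrum is not contained in $[1/2,2]$. This affects only a negligible event. Set
$$\lambda=V_n^{-1}M,\qquad\lambda^0=(V^0)^{-1}M^0,\qquad H^0=\tfrac12(M^0)^\top\lambda^0.$$

**Lemma 6.** Let $\Pi_0$ be any deterministic probability measure on $\Theta$, let $\beta\ge1$, and fix $a\ge2$. Suppose that
$$N:=\int e^{-\beta H}d\Pi_0\ge\exp(-m\ell^a)\quad\text{w.o.p.}$$
There is $C_0=C_0(a,K)$ such that, if $\varepsilon:=\ell^{C_0}\sqrt{\beta m/n}\le1/2$, a draw $\theta$ from $e^{-\beta H}\Pi_0/N$ is $\varepsilon$-stable and satisfies $|M(\theta)|\prec\sqrt{m/\beta}$.

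If $\xi,\xi'$ are independent $\mathcal N(0,I_m)$ vectors, then $(\theta,Z+\xi)$ and $(\theta,Z+\xi,\lambda+\xi')$ are also $\varepsilon$-stable.

*Proof.* Take $q^0=e^{-\beta H^0}/N^0$, where $N^0=\int e^{-\beta H^0}d\Pi_0$. Put $L=m\ell^a$. The logarithmic powers below do not depend on $C_0$, which is chosen last.

*Step 1: the criterion is small under both laws.* By (F1), Fubini's theorem and Markov's inequality, w.o.p. $\Pi_0(|g_1|>\ell L)\le e^{-2L}$. Thus the complement of
$$\mathcal A=\{\theta:\ \beta H\le2L,\ |g_1|\le\ell L\}$$
contributes at most $2e^{-2L}$ to $N$. Hence, w.o.p., $\theta\in\mathcal A$ and $\Pi_0(\mathcal A)\ge e^{-L}/2$. Since $|M|^2\le4H$, the bound on $|M|$ follows.

For large $C_0$ we have $\beta\ell^2L/n\le1$. On $\mathcal A$, therefore,
$$\beta H^0\le\beta|M^0|^2\le2\beta|M|^2+2L\le18L.$$
So $N^0\ge e^{-20L}$ w.o.p., and $\beta H^0\le21L$ w.o.p. under $Q^0$.

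Let $\mathcal E$ be the event that $\beta H^0\le21L$, that $|v_1|\le\sqrt m\ell^2$, and that neither matrix was replaced. It holds w.o.p. under both laws. On $\mathcal E$ we have $|\lambda^0|\le\ell^C\sqrt{m/\beta}$.

*Step 2: deletion under $Q^0$.* On $\mathcal E$ put
$$r=M-V_n\lambda^0=g_1/\sqrt n-v_1(v_1^\top\lambda^0)/n.$$
Then $\lambda-\lambda^0=V_n^{-1}r$, and expansion of the quadratic form gives
$$\Lambda:=\beta(H-H^0)=\beta\Big\{\frac{g_1^\top\lambda^0}{\sqrt n}-\frac{(v_1^\top\lambda^0)^2}{2n}+\frac12r^\top V_n^{-1}r\Big\}.\tag{4}$$
Under $Q^0$, $D_1$ is independent of $(\theta,\lambda^0)$. By (F1),
$$|g_1^\top\lambda^0|+|v_1^\top\lambda^0|\prec\sqrt{m/\beta},\qquad|r|\prec\sqrt{m/n}.$$
Thus $\mathcal E'=\mathcal E\cap\{|\Lambda|\le\varepsilon_0\}$ holds w.o.p. under $Q^0$, for some $\varepsilon_0=\ell^C\sqrt{\beta m/n}$. For large $C_0$, $\varepsilon_0\le\varepsilon/6$.

*Step 3: change of measure.* The last term in (4) is nonnegative. Let $u$ be the direction of $\lambda^0$. On $\mathcal E$,
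$$-\Lambda\le\ell^C\big(\sqrt{\beta m/n}+m^{3/2}/n\big)(|u^\top g_1|+|u^\top v_1|)\le\frac{|u^\top g_1|+|u^\top v_1|}{4K}.$$
Hence $\mathbb E^0[e^{-2\Lambda}1_{\mathcal E}]\le2$. By Cauchy–Schwarz, $\mathbb E^0[e^{-\Lambda}1_{\mathcal E\setminus\mathcal E'}]$ is negligible.

Now $q/q^0=e^{-\Lambda}/T$, where $T=\int e^{-\Lambda}q^0\,d\Pi_0$. By Markov's inequality, the conditional $Q^0$-probability of $\mathcal E'$ given the sample is w.o.p. at least $1-1/n\ge e^{-\varepsilon_0}$. So $T\ge e^{-2\varepsilon_0}$ w.o.p. Together with the preceding paragraph, this shows that $\mathcal E'$ holds w.o.p. under $Q$ too.

The conditional $Q$-probability of $\mathcal E'$ is at most $e^{\varepsilon_0}/T$, and it is w.o.p. at least $e^{-\varepsilon_0}$. So $T\le e^{2\varepsilon_0}$ w.o.p. We conclude that $|\log(q/q^0)|\le3\varepsilon_0\le\varepsilon/2$ w.o.p. under both laws.

*Step 4: adding noise.* Let $b$ be the difference between $(Z,\lambda)$ and its leave-one-out version $(M^0(\theta^*),\lambda^0)$. Step 2 and (F1) give $|b|\prec\sqrt{m/n}$ under $Q^0$, and (2) gives the same under $Q$.

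Center the noisy vector at the leave-one-out version under $Q^0$. Under either law, the additional log density ratio is $b^\top(\xi,\xi')\pm|b|^2/2$, with the noise independent of $b$. Its absolute value is $\prec\sqrt{m/n}$, so it is at most $\varepsilon/2$ w.o.p. The same argument applies without $\lambda$. ∎

## 4. Proof of Theorem 1

Multiplying $g$ and $v$ by $\bar V^{-1/2}$, and transforming $V_0$ accordingly, leaves $H$ unchanged. After enlarging $K$, we may therefore assume $\bar V=I$. Put
$$h(\theta)=\sqrt n\,G(\theta-\theta^*),\qquad H_*(\theta)=\tfrac12|Z+h(\theta)|^2.$$
The constant $C_1$ is chosen last.

### 4.1 Localization

Summing the first condition in (P) over $a,b$ gives $\pi(S^*)\ge e^{-Cm\ell}$. Hence the ball of radius $n^{-1/2}$ about $\theta^*$ has prior mass at least $e^{-Cm\ell}$. On this ball $\sqrt n|\gamma|\le C$. By (F2), Fubini and Markov, w.o.p. $H\le Cm\ell^2$ on at least half of the ball's prior mass. Thus $N\ge e^{-m\ell^3}$ w.o.p., and Lemma 6 applies with $\beta=1$ and $\varepsilon\prec\sqrt{m/n}$.

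Let $\theta\sim\Pi$. Its density with respect to $\Pi_0$ is at most $1/N$. So (F2) with $x=2m\ell^3$ and Fubini give $|\mathbb G_ng_\theta|\prec\sqrt m$. Since $|M(\theta)|\prec\sqrt m$, condition (A4) yields
$$|\theta-\theta^*|\prec\sqrt{m/n}.\tag{5}$$

### 4.2 Increments of the criterion

**Lemma 7.** Let $\theta\sim\Pi$. Let $\xi\sim\mathcal N(0,I_m)$ and an auxiliary variable $\zeta$ be independent of each other and of everything else. Suppose $\theta'$ is a function of $(\theta,Z+\xi,\zeta)$ with $|\theta'-\theta^*|\prec\sqrt{m/n}$. Put
$$\Delta=1+\sqrt n|\theta'-\theta|,\qquad R=H(\theta')-H(\theta)-H_*(\theta')+H_*(\theta).$$
Then
$$|R|\prec\sqrt{\kappa\Delta}+\kappa^2\Delta^2.\tag{6}$$
In particular, $|R|\le\Delta^2/\ell^2$ w.o.p. if $C_1$ is large.

*Proof.* Put $s=\kappa\Delta+\sqrt{\kappa\Delta}$ and note that $\Delta\prec\sqrt m$. Define
$$\eta=h(\theta')-h(\theta),\quad R_1=M(\theta')-M(\theta)-\eta,\quad R_0=M(\theta)-Z-h(\theta).$$
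Let $u$ be a unit vector that is a function of $(\theta,Z+\xi,\zeta,\lambda+\xi')$, or of $(\theta,Z+\xi,\zeta,\xi')$. Both elements are stable by Lemma 6.

Apply Lemma 5 to $u^\top(g_{\theta'}-g_\theta)$ and to $u^\top(g_\theta-g_{\theta^*})$, setting these functions to zero unless $\theta,\theta'\in B^*$. Use (A2) for their $L^1$ norms and (A3) for their means. This gives
$$|u^\top R_1|\prec s/\sqrt m,\qquad|u^\top R_0|\prec\kappa+(m/n)^{1/4}.\tag{7}$$

Taking the coordinate vectors in (7) gives $|R_1|\prec s$. Taking the directions of $\lambda+\xi'$ and of $\xi'$, whose lengths are $\prec\sqrt m$, and subtracting gives $|\lambda^\top R_1|\prec s$. Taking the direction of $\eta$, and using $|\eta|\le K\Delta\prec\sqrt m$, gives
$$|\eta^\top R_1|\prec s,\qquad|\eta^\top R_0|\prec\kappa\Delta+\Delta(m/n)^{1/4}\prec s.$$

With $J=V_n^{-1}-I$, direct expansion gives
$$R=\lambda^\top R_1+\eta^\top(R_0+R_1)+\tfrac12|R_1|^2+\eta^\top JM(\theta)+\tfrac12(\eta+R_1)^\top J(\eta+R_1).$$
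By (3), the last two terms are $\prec\kappa\Delta+s^2$ in absolute value. Hence $|R|\prec s+s^2$, which implies (6). The final assertion follows because the right side of (6) is at most $2\sqrt\kappa\,\Delta^2$. ∎

### 4.3 Selection

Suppose the draw $\theta$ has support $S\ne S^*$. Put
$$S_0=S\cap S^*,\quad a=|S\setminus S^*|,\quad b=|S^*\setminus S|,\quad r=a+b.$$
Decompose orthogonally
$$h(\theta)=\sqrt n\,Gy+w,\qquad y\in\mathbb R^{S_0},\quad w\perp G\mathbb R^{S_0}.$$
Let $\zeta$ be uniform on $[-1/n,1/n]^p$, and define a point in the true model by
$$\theta'=\theta^*+y+\zeta_{S^*\setminus S}\in\mathbb R^{S^*}.$$
If $S=S^*$, set $\theta'=\theta$. By (5), Lemma 7 applies, and $\Delta\le2+K|w|$.

The term $\zeta$ changes $H_*$ by $\prec\kappa$. Thus $H_*(\theta)-H_*(\theta')=w^\top Z+|w|^2/2+o(1)$ w.o.p. Let $\mathcal G$ be the event that $\theta'\in B^*$ and
$$H(\theta)\ge H(\theta')+w^\top Z+(\tfrac12-\tfrac1\ell)|w|^2-1,\qquad\prod_{j\in S}\varphi(\theta_j)\le2K^r\prod_{j\in S^*}\varphi(\theta'_j).$$
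The event $\{S\ne S^*\}\setminus\mathcal G$ is negligible. The first inequality follows from Lemma 7. The second follows from (P) and $\sqrt m|\theta-\theta'|\prec\kappa$.

Fix $S$ and put $t=\theta_{S\setminus S^*}\in\mathbb R^a$. The map $\theta\mapsto(y,t)$ has unit Jacobian. The vector $w$ depends only on $t$: it is the component of $\sqrt n\,G(t-\theta^*_{S^*\setminus S})$ orthogonal to $G\mathbb R^{S_0}$. So $w$ lies in a deterministic subspace $F_S$ of dimension $r$, and
$$K^2|w|^2\ge n|t|^2+b\ell^4.\tag{8}$$

The map $(y,\zeta_{S^*\setminus S})\mapsto\theta'$ is a translation, and $\zeta_{S^*\setminus S}$ has density at most $n^b$. Integrating over these variables reproduces at most the posterior mass of $S^*$, which is at most one. Consequently
$$\mathbb P(S,\mathcal G\mid\text{sample})\le6\,\frac{\pi(S)}{\pi(S^*)}K^rn^b\int_{\mathbb R^a}e^{-w^\top Z-(1/2-1/\ell)|w|^2}dt.\tag{9}$$
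When $a=0$, the integral means evaluation at a single point.

There are at most $p^r$ sets with a given $r$. By (F2) with $x=3r\ell$, with probability at least $1-1/n$ the projection of $Z$ on every $F_S$ has length at most $C_3\sqrt{r\ell}$. Split the integral in (9) at $|w|=C_4\sqrt{r\ell}$, where $C_4\ge8C_3$ is a large constant.

*Outer region.* On the event just described, the exponent is at most
$$-|w|^2/4\le-C_4^2r\ell/8-n|t|^2/(8K^2).$$
So the integral is at most $n^{-C_4^2r/8}$. By (P), these contributions sum over $S$ to at most $1/n$.

*Inner region.* If this region is nonempty, (8) forces $b\le a/\ell$. Then $a\ge1$, $r\le2a$ and $n^b\le e^a$. By (8) again, $t$ lies in a ball of radius $C\sqrt{a\ell/n}$, whose volume is at most $(C\sqrt{\ell/n})^a$. By (F3) and $\|V-I\|\le C/\ell$, the expected integrand is at most $\exp(C|w|^2/\ell)\le C^a$. By (P), the expected total contribution is at most
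$$\sum_{a\ge1}\big(Cp\sqrt{\ell/n}\big)^a\le2Cp\sqrt{\ell/n}.$$
This proves (i).

### 4.4 Gaussian marginals

On $\mathbb R^{S^*}$, the vector $A\theta$ is an affine function of the projection $x=P_Fh(\theta)$ onto a deterministic subspace $F\subset G\mathbb R^{S^*}$ of dimension at most $d$. Write $h(\theta)=x+y$. Under $\Gamma$, the law $\Gamma^F$ of $x$ is the standard Gaussian on $F$ centered at $x_0=-P_FZ$.

When $S=S^*$, define $\theta'\in\mathbb R^{S^*}$ by
$$h(\theta')=x'+y,\qquad x'=-P_F(Z+\xi).$$
Otherwise set $\theta'=\theta$. Lemma 7 applies.

Given the sample, let $\nu$ be the law of $(x,y,x')$ restricted to $\{S=S^*\}$. Under $\nu$, the variable $x'$ is an independent draw from $\Gamma^F$. Let $\tilde\nu$ be the image of $\nu$ under the exchange of $x$ and $x'$. Both measures have mass $\Pi(S=S^*)$, and the $x$-marginal of $\tilde\nu$ is $\Pi(S=S^*)\,\Gamma^F$.

We have $H_*(\theta')-H_*(\theta)=\frac12|x'-x_0|^2-\frac12|x-x_0|^2$. So when $\theta,\theta'\in B^*$, the ratio of the density of $\tilde\nu$ to that of $\nu$ is $e^{-R'}$, where
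$$R'=R+\sum_{j\in S^*}\log\frac{\varphi(\theta_j)}{\varphi(\theta'_j)}.$$
The sum has absolute value at most $K^2\kappa\Delta$. Hence $R'$ satisfies both bounds of Lemma 7.

Let $\mathcal G'$ be the set where these bounds hold, $\theta,\theta'\in B^*$, and $|x'-x_0|\le\sqrt d\,\ell$. Its complement has negligible expected $\nu$-mass. Put $t=|x-x_0|$. On $\mathcal G'\cap\{t>\sqrt d\,\ell\}$ we have $\Delta\le3Kt$, so $|R'|\le t^2/4$. Therefore
$$\nu(\mathcal G',\,t>\sqrt d\,\ell)\le\int_{t>\sqrt d\,\ell}e^{t^2/4}\,d\Gamma^F\le2^de^{-d\ell^2/8}.$$
Thus $\Delta\le C\sqrt d\,\ell$ outside a set of negligible expected $\nu$-mass.

Since the two measures have equal mass, their distance is the integral against $\nu$ of the positive part of one minus the density ratio. On $\mathcal G'$ this integrand is at most $\min(1,|R'|)$. By (6),
$$\mathbb E\sup_B|\nu(B)-\tilde\nu(B)|\prec(\kappa\sqrt d)^{1/2}=(m^2d/n)^{1/4}.$$
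Passing to the $x$-marginals and adding $\mathbb E\,\Pi(S\ne S^*)$ proves (ii).

For (iii), take $d=1$ and $C_1>4C_2$. By (ii), the posterior $\alpha$-quantile of $u^\top\theta$ is
$$u^\top\bar\theta+(\Phi^{-1}(\alpha)+o_P(1))\sqrt{u^\top\Sigma u/n}.$$
The standardized error of $u^\top\bar\theta$ equals $z^\top Z$ for a deterministic unit vector $z$. It converges to $\mathcal N(0,1)$ by the Berry–Esseen theorem and $\|V-I\|\to0$. The latter also makes $u^\top\Sigma u$ asymptotically equivalent to $u^\top(G_*^\top V^{-1}G_*)^{-1}u$. ∎

## 5. Proof of Theorem 2

Replace $g$ by $G^{-1}g$ and enlarge $K$, so that $G=I$. Let $B$ be the ball of radius $r_0=1/(8K)$ about $\theta^*$, and put $\rho=2\ell^{2K}p/n$. By (A3), (U) and $\sqrt{xy}\le x/4+y$, w.o.p. all $\theta,\theta'\in B$ satisfy
$$|\bar g(\theta)-\bar g(\theta')-(\theta-\theta')|\le\tfrac12|\theta-\theta'|+\rho.\tag{10}$$
In particular,
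$$|\theta-\theta'|\le2\big(|\bar g(\theta)|+|\bar g(\theta')|+\rho\big).\tag{11}$$

*Existence.* Set $t_0=\theta^*$ and $t_{j+1}=t_j-\bar g(t_j)$. While the iterates remain in $B$, (10) gives
$$|\bar g(t_{j+1})|\le\tfrac12|\bar g(t_j)|+\rho.$$
Since $|\bar g(\theta^*)|\prec\sqrt{p/n}$, induction shows that the first $\lceil\log_2n\rceil$ iterates stay within $o(1)$ of $\theta^*$. The last of them satisfies $|\bar g|\le3\rho$. This proves existence. By (10), $|\bar g|\le6\rho$ on the ball of radius $1/n$ about that iterate.

*Tempered draws.* Let $\Pi_0$ be uniform on $B$ and take $V_n=I$. The small ball just found has $\Pi_0$-mass at least $n^{-p}$. For $1\le\beta\le n/p$, we have $\beta H\le72\,p\,\ell^{4K}$ on it. Hence the hypothesis of Lemma 6 holds with an exponent $a$ that does not depend on $\beta$.

Put
$$\beta_j=2^j,\qquad\varepsilon_j=\ell^{C_0}\sqrt{\beta_jp/n},\qquad\delta_j=\sqrt{p/(n\beta_j)}.$$
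Let $J$ be the largest integer with $\varepsilon_J\le1/2$. Then $0\le J\le2\ell$ and $p/n\le\delta_J\prec p/n$.

Given the sample, draw $\theta_0,\dots,\theta_J$ independently, with $\theta_j$ having density proportional to $e^{-\beta_jH}$ on $B$. Put $\theta_{-1}=\theta^*$. Lemma 6 gives $|\bar g(\theta_j)|\prec\delta_j$. By (11),
$$|\theta_j-\theta_{j-1}|\prec\delta_j\qquad(0\le j\le J).$$

*Chaining.* The pair $(\theta_{j-1},\theta_j)$ is $2\varepsilon_j$-stable. Lemma 5 and (A2) give
$$|u^\top\mathbb G_n(g_{\theta_j}-g_{\theta_{j-1}})|\prec\sqrt n\,\varepsilon_j\delta_j+\sqrt{\delta_j}+n^{-1/2}\prec\frac p{\sqrt n}+\Big(\frac pn\Big)^{1/4}.\tag{12}$$
The essential point is that $\varepsilon_j\delta_j=\ell^{C_0}p/n$ at every temperature: the draws approach each other at exactly the rate at which stability is lost.

By (11), every approximate root satisfies $|\hat\theta-\theta_J|\prec p/n$. At this distance (U) gives
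$$|\mathbb G_n(g_{\hat\theta}-g_{\theta_J})|\prec p/\sqrt n.$$
Adding the $J+1$ bounds (12), we obtain, uniformly over approximate roots,
$$|u^\top\mathbb G_n(g_{\hat\theta}-g_{\theta^*})|\prec p/\sqrt n+(p/n)^{1/4}.$$
This statement involves only the sample.

Finally,
$$\sqrt n\,\bar g(\hat\theta)=Z+\sqrt n\,\gamma(\hat\theta)+\mathbb G_n(g_{\hat\theta}-g_{\theta^*}).$$
The left side has norm $\prec p/\sqrt n$. By (11), $|\hat\theta-\theta^*|\prec\sqrt{p/n}$, so (A3) gives $\sqrt n|\gamma(\hat\theta)-(\hat\theta-\theta^*)|\prec p/\sqrt n$. This proves (1). ∎

## 6. Proof of Corollary 3

*Conditions (A1)–(A4).* Condition (A1) is immediate. The density bound gives
$$P|u^\top(g_\theta-g_{\theta'})|\le K\,\mathbb E\big[|u^\top W|\,|X^\top(\theta-\theta')|\big]\le C|\theta-\theta'|,$$
which is (A2). The Lipschitz bound on $f$ and Hölder's inequality give $\|\nabla\gamma(\theta)-G\|\le C|\theta-\theta^*|$, which implies (A3).

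If $W=X$, then $\gamma$ is the gradient of a convex function and $G\succeq I/K$. For unit $u$, the function $t\mapsto u^\top\gamma(\theta^*+tu)$ is nondecreasing and is at least $t/(2K)$ for $0\le t\le c$. This gives (A4).

*Condition (U).* We first show that, w.o.p.,
$$\sup_{|u|=1}\sum_i(|u^\top W_i|-\ell^2)_+\le2p\ell^2.\tag{13}$$
For fixed $u$, each summand $T_i$ satisfies $\mathbb Ee^{T_i/K}\le1+2e^{-\ell^2/K}\le1+1/n$. So the sum exceeds $p\ell^2$ with probability at most $e^{1-p\ell^2/K}$. A union bound over an $n^{-2}$-net with at most $(3n^2)^p$ points proves (13), since $\max_i|W_i|\le n$ w.o.p.

We also use the Vapnik–Chervonenkis relative deviation inequality (Boucheron, Bousquet and Lugosi 2005, Theorem 5.1). For a class of sets of VC dimension $O(p)$, it gives w.o.p., for all sets $A$ in the class,
$$|P_nA-PA|\le C\big(\sqrt{PA\cdot p\ell^2/n}+p\ell^2/n\big).\tag{14}$$

Up to an error of size $(|u^\top W|-\ell^2)_+$,
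$$u^\top W=\int_0^{\ell^2}\big(1\{u^\top W>t\}-1\{u^\top W<-t\}\big)\,dt.$$
Multiply by $1\{Y\le X^\top\theta\}-1\{Y\le X^\top\theta'\}$. The integrand becomes a signed sum of four indicators of intersections of three half-spaces in $\mathbb R^{2p+1}$. These sets form a class of VC dimension $O(p)$, and each has probability at most $C\min(1,|\theta-\theta'|)$.

Integrate (14) over $t$. The error term is controlled by (13), and its expectation is negligible. This proves (U) on all of $\mathbb R^p$, even with $|\theta-\theta'|$ replaced by $\min(1,|\theta-\theta'|)$.

*The estimators.* In case (b), the existence part of Theorem 2 gives $|\bar g(\hat\theta)|\prec p/n$. The global form of (U) then gives $|\gamma(\hat\theta)|=o(1)$ w.o.p. By (A4), $\hat\theta$ is an approximate root.

In case (a), the vector $\bar g(\theta)$ is a subgradient of the convex empirical check loss. Choose a small constant $r\le r_0$. By (A3) and (U), w.o.p. on the sphere $|\theta-\theta^*|=r$,
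$$(\theta-\theta^*)^\top\bar g(\theta)\ge r^2/K-Cr^3-o(1)>0.$$
By convexity every minimizer lies inside this sphere.

Since $Y$ has a conditional density, almost surely no $\theta$ fits more than $p$ observations exactly. At a minimizer, the subgradient condition expresses $n\bar g(\hat\theta)$ as $\sum c_iX_i$ over the exactly fitted observations, with $0\le c_i\le1$. By (13), $|\bar g(\hat\theta)|\le3\ell^2p/n$. So $\hat\theta$ is an approximate root w.o.p.

In both cases (1) follows from Theorem 2. The distributional bound follows from (1), the Berry–Esseen theorem for $u^\top G^{-1}Z$, and $\sigma_u\ge c$. ∎

## 7. Proof of Theorem 4

In all three examples, $\Theta$ is the unit ball, $\theta^*=0$, $\varphi$ is uniform on $[-1,1]$, and $V_n=V$. In (a) and (b) the assumptions are immediate from the formulas.

**(a)** Let $D=(X,U)\sim\mathcal N(0,I_p)$ with $U$ scalar. Write $\theta=(\mu,\psi)$, use no selection, and take
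$$g(D,\theta)=(\mu-X,\ \psi-|\mu|^2-U).$$
Here $G=V=I$, and the process in (U) vanishes. The root satisfies
$$\sqrt n\,\hat\psi=\sqrt n\,\bar U+\sqrt n|\bar X|^2.$$
The last term has the law of $\chi^2_{p-1}/\sqrt n$ and tends to one.

The map $(\mu,\psi)\mapsto(\mu,\psi-|\mu|^2)$ has unit Jacobian. Apart from a truncation of vanishing mass, a posterior draw is therefore
$$\mu=\bar X+\xi/\sqrt n,\qquad\psi=\bar U+|\mu|^2+\xi'/\sqrt n,$$
with independent standard Gaussian $\xi,\xi'$. Hence $\sqrt n\,\psi=\sqrt n\,\bar U+2+\xi'+o_P(1)$. An interval of nominal level $2\Phi(z)-1$ has limiting coverage $\Phi(z-2)-\Phi(-z-2)$, which is smaller.

**(b)** Let $D\sim\mathcal N(0,I_m)$ and $g(D,\theta)=(1-\theta)D+\theta e_1$, where $e_1$ is the first coordinate vector. Give the two models equal prior mass. Then
$$H(0)-H(\theta)=(\theta-\theta^2/2)|Z|^2-\theta(1-\theta)\sqrt n\,Z_1-n\theta^2/2.$$
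We have $|Z|^2=(1+o_P(1))m$ and $\sqrt n\,Z_1=o_P(m)$. With probability tending to one, the display is therefore at least $\theta m/3\ge m^2/(6n)\ge\ell$ for all $\theta\in[m/(2n),m/n]$. The posterior odds against the true, empty model are then at least $(m/(4n))e^\ell=m/4\to\infty$.

**(c)** Let $(Y,X,U)$ be standard Gaussian in $\mathbb R^{1+p+(m-p)}$. Use quantile moments with $\tau=1/2$, $W=(X,U)$ and no selection. Condition (Q) holds. Condition (A4) follows from the first $p$ moments, which are those of ordinary median regression. The law $\Gamma$ has covariance $\pi I_p/(2n)$ and does not depend on the $U_i$. The hypotheses force $p\to\infty$.

Given the sample, draw $\theta,\theta'$ independently from $\Gamma$. With probability tending to one, both lie in $\Theta$ and $|\theta-\theta'|\asymp\sqrt{p/n}$. Let $s_i(\theta)=2\cdot1\{Y_i\le X_i^\top\theta\}-1$, and let $\delta$ be the fraction of indices with $s_i(\theta)\ne s_i(\theta')$.

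The population probability of disagreement is the angle between $(\theta,-1)$ and $(\theta',-1)$ divided by $\pi$. This is comparable to $|\theta-\theta'|$. By (14), $\delta\asymp\sqrt{p/n}$ with probability tending to one.

Let $A$ and $B$ be the sums of $n^{-1/2}U_is_i(\theta)$ over the agreeing and disagreeing indices, respectively. Given $\theta,\theta'$ and all $(X_i,Y_i)$, they are independent with laws $\mathcal N(0,(1-\delta)I)$ and $\mathcal N(0,\delta I)$. The last $m-p$ moments contribute
$$\tfrac12|A+B|^2-\tfrac12|A-B|^2=2A^\top B$$
to $H(\theta)-H(\theta')$. Conditioning also on $A$, this is Gaussian with variance $4\delta|A|^2\asymp m\sqrt{p/n}\to\infty$.

Let $F=d\Pi/d\Gamma$. All other terms of $\log F(\theta)-\log F(\theta')$ are fixed by this conditioning. So its absolute value tends to infinity in probability. For fixed $0<t<1$, Markov's inequality gives $\Gamma(F>1/t)\le t$. Hence
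$$1-\mathrm{TV}(\Pi,\Gamma)=\int\min(F,1)\,d\Gamma\le2t+\Gamma(t\le F\le1/t).$$
The square of the last term is at most the conditional probability that $|\log F(\theta)-\log F(\theta')|\le2\log(1/t)$. This tends to zero in probability. Letting $t\downarrow0$ completes the proof. ∎

## References

- Asadi, A., Abbe, E. and Verdú, S. (2018). Chaining mutual information and tightening generalization bounds. *NeurIPS*.
- Belloni, A. and Chernozhukov, V. (2009). On the computational complexity of MCMC-based estimators in large samples. *Ann. Statist.* 37.
- Belloni, A., Chernozhukov, V., Chetverikov, D. and Fernández-Val, I. (2019). Conditional quantile processes based on series or many regressors. *J. Econometrics* 213.
- Boucheron, S., Bousquet, O. and Lugosi, G. (2005). Theory of classification: a survey of some recent advances. *ESAIM Probab. Stat.* 9.
- Chernozhukov, V. and Hong, H. (2003). An MCMC approach to classical estimation. *J. Econometrics* 115.
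- Dimitrakakis, C., Nelson, B., Zhang, Z., Mitrokotsa, A. and Rubinstein, B. (2013). Bayesian differential privacy through posterior sampling. arXiv:1306.1066.
- Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O. and Roth, A. (2015). Preserving statistical validity in adaptive data analysis. *STOC*.
- Feldman, V. and Steinke, T. (2017). Generalization for adaptively-chosen estimators via stable median. *COLT*.
- Freedman, D. (1975). On tail probabilities for martingales. *Ann. Probab.* 3.
- He, X., Pan, X., Tan, K. M. and Zhou, W.-X. (2023). Smoothed quantile regression with large-scale inference. *J. Econometrics* 232. arXiv:2012.05187.
- He, X. and Shao, Q.-M. (2000). On parameters of increasing dimensions. *J. Multivariate Anal.* 73.
- Katsevich, A. (2023). Improved dimension dependence in the Bernstein–von Mises theorem via a new Laplace approximation bound. arXiv:2308.06899.
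- Kiefer, J. (1967). On Bahadur's representation of sample quantiles. *Ann. Math. Statist.* 38.
- Kim, J.-Y. (2002). Limited information likelihood and Bayesian analysis. *J. Econometrics* 107.
- Li, C. and Jiang, W. (2016). On oracle property and asymptotic validity of Bayesian generalized method of moments. *J. Multivariate Anal.* 145. arXiv:1405.6693.
- Li, H. and Lu, X. (2026). Bernstein–von Mises theorem for sparse generalized linear models. arXiv:2605.27137.
- Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.
- McSherry, F. and Talwar, K. (2007). Mechanism design via differential privacy. *FOCS*.
- Newey, W. K. and Smith, R. J. (2004). Higher order properties of GMM and generalized empirical likelihood estimators. *Econometrica* 72.
- Pan, X. and Zhou, W.-X. (2021). Multiplier bootstrap for quantile regression: non-asymptotic theory under random design. *Inf. Inference* 10.
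- Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. *Ann. Statist.* 16.
- Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12.
- Welsh, A. H. (1989). On M-processes and M-estimation. *Ann. Statist.* 17.
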